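\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\dv}{\operatorname{div}}

\title[Global stability of flat vortex sheets]{Global stability of flat vortex sheets with surface tension in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that small localized perturbations of the flat interface between two irrotational ideal fluids in $\R^3$, with surface tension and without gravity, give global smooth solutions which decay and scatter. The densities are arbitrary, and the estimates are uniform in their ratio.
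\end{abstract}

\maketitle

\section{Introduction}

Let two incompressible inviscid fluids of densities $\rho_1,\rho_2\ge0$ occupy the regions
\[
\mathcal D_1(t)=\{z<h(t,x)\},\qquad \mathcal D_2(t)=\{z>h(t,x)\},\qquad (x,z)\in\R^2\times\R .
\]
Assume that their velocities are square integrable gradients $\nabla_{x,z}\phi_j$, and that the interface carries a positive surface tension. After a change of units, the surface tension coefficient is $1$ and $\rho_1+\rho_2=1$. With $\sigma_1=1$, $\sigma_2=-1$ and $\nabla=\nabla_x$, the two-fluid Euler equations read
\begin{equation}\label{euler}
\left\{
\begin{aligned}
&\Delta_{x,z}\phi_j=0 &&\text{in }\mathcal D_j(t),\\
&\partial_th=\partial_z\phi_j-\nabla h\cdot\nabla\phi_j &&\text{on }z=h,\\
&\sum_{j=1,2}\sigma_j\rho_j\Big(\partial_t\phi_j+\frac12|\nabla_{x,z}\phi_j|^2\Big)=\dv\frac{\nabla h}{\sqrt{1+|\nabla h|^2}} &&\text{on }z=h.
\end{aligned}\right.
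\end{equation}
The tangential velocity jumps across the interface, which is therefore a vortex sheet. We normalize the traces $\psi_j=\phi_j|_{z=h}$ to lie in $\dot H^{1/2}\subset L^4$. The state of the system is determined by $h$ and $\psi=\rho_1\psi_1-\rho_2\psi_2$, and we put
\[
u=|D|h+i|D|^{\frac12}\psi,\qquad \Lambda=|D|^{\frac32},\qquad |D|=\sqrt{-\Delta}.
\]
The linearization of (\ref{euler}) at rest is $\partial_tu+i\Lambda u=0$.

For $\rho_2=0$, (\ref{euler}) is the capillary water wave system. For $\rho_1=\rho_2$ it is the classical vortex sheet problem with surface tension, in which gravity would cancel from the equations. As soon as both densities are positive, the sheet is subject to the Kelvin--Helmholtz instability, and without surface tension the problem is ill-posed in Sobolev spaces \cite{Eb}.

We recall some of the known results. Local well-posedness with surface tension is due to Ambrose \cite{A} in two dimensions and to Ambrose--Masmoudi \cite{AM} in three. Cheng--Coutand--Shkoller \cite{CCS} and Shatah--Zeng \cite{SZ} allowed vorticity in the bulk, and Lannes \cite{La} found a stability criterion which controls the existence time when the surface tension is small. Near a circular sheet in the plane, Murgante--Roulley--Scrobogna constructed steady solutions \cite{MRS1} and obtained almost global existence \cite{MRS2}. In magnetohydrodynamics, where a magnetic field stabilizes the sheet, Cai--Lei \cite{CL} proved global stability in two dimensions.

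For a single fluid the global theory is well developed. In three dimensions, gravity waves were treated by Germain--Masmoudi--Shatah \cite{GMS1} and Wu \cite{Wu}, and recently for nonlocalized data by Ifrim--Pineau--Tataru \cite{IPT}. Capillary waves were treated by Germain--Masmoudi--Shatah \cite{GMS2}, and gravity-capillary waves by Deng--Ionescu--Pausader--Pusateri \cite{DIPP}. For capillary waves in two dimensions, see \cite{IT,IP1}.

For two fluids, the question of global regularity was raised by Fefferman--Ionescu--Lie \cite[Section 1]{FIL}, and the absence of any such result is noted again in the survey of Ionescu--Pusateri \cite[Section 4]{IP2}. To our knowledge it has remained open for (\ref{euler}) whenever $\rho_1\rho_2>0$. We settle it for small localized data. Write $\Omega=x_1\partial_2-x_2\partial_1$ and $H^\infty=\bigcap_sH^s(\R^2)$.

\begin{theorem}\label{main}
Given $0<\delta\le\frac12$, there are $\epsilon_0,\kappa>0$ such that the following holds for all $\rho_1,\rho_2\ge0$ with $\rho_1+\rho_2=1$. Suppose that $(x\cdot\nabla)^j\Omega^lu_0\in H^\infty$ for all $j,l\ge0$, and that
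\begin{equation}\label{data}
\sum_{j+l\le40}\Big(\|(x\cdot\nabla)^j\Omega^lu_0\|_{H^{160}}+\||D|^{-\delta}(x\cdot\nabla)^j\Omega^lu_0\|_{L^2}\Big)\le\epsilon\le\epsilon_0 .
\end{equation}
Then (\ref{euler}) with data $h_0=|D|^{-1}\operatorname{Re}u_0$, $\psi_0=|D|^{-1/2}\operatorname{Im}u_0$ has a unique global solution with $u\in C^\infty(\R;H^\infty)$. For all $t\in\R$,
\begin{gather}
\|u(t)\|_{H^{41}}+\langle t\rangle^{\frac{2\delta}3}\|h(t)\|_{L^\infty}+\langle t\rangle^{\frac23}\|\nabla h(t)\|_{L^\infty}\lesssim\epsilon,\label{res1}\\
\|\nabla^2h(t)\|_{L^\infty}+\sum_{j=1,2}\|\nabla_{x,z}\phi_j(t)\|_{L^\infty(\mathcal D_j(t))}\lesssim\epsilon\langle t\rangle^{-1}.\label{res2}
\end{gather}
Moreover, there are $u_\pm\in H^{41}$ such that
\begin{equation}\label{res3}
\|u(t)-e^{-it\Lambda}u_\pm\|_{H^{41}}\lesssim\epsilon^2|t|^{-\kappa},\qquad \pm t\ge1 .
\end{equation}
The implicit constants depend only on $\delta$.
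\end{theorem}

Small multiples of any pair of Schwartz functions $(h_0,\psi_0)$ are admissible. Since the estimates are uniform, we can also neglect a light upper fluid for all time. On a fixed time interval this limit was studied in \cite{CCS2}.

\begin{corollary}\label{cor}
Let $u,\tilde u$ be the solutions given by Theorem \ref{main} for the same $u_0$ and the densities $(\rho_1,\rho_2)$, $(\tilde\rho_1,\tilde\rho_2)$. Then, with $C=C(\delta)$,
\[
\sup_{t\in\R}\|u(t)-\tilde u(t)\|_{L^2}\lesssim\epsilon\,|\rho_2-\tilde\rho_2|^{1-C\epsilon}.
\]
\end{corollary}

The closest earlier result is that of \cite{GMS2}, which concerns $\rho_2=0$. It needs fewer derivatives than (\ref{data}), and its low frequency hypothesis corresponds to $\delta$ close to $\frac12$. We do not treat gravity with unequal densities, finite depth, or two-dimensional fluids.

The proof follows the scheme by which Li \cite{Li} proved the stability of planes under the skew mean curvature flow, a scheme which goes back to Klainerman \cite{Kl}. One writes the moving surface as a graph and estimates it in two ways. A high order energy built from the structure of the flow loses no derivatives. Decay is obtained from Duhamel's formula for the flat propagator, where the whole quasilinear part is a source term and the energy pays for the lost derivatives. In \cite{Li} the nonlinearity is cubic, and two factors decaying in $W^{k,q}$ make it integrable in time. We handle all terms of degree at least three in the same way.

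Two further points are needed here. The first is a replacement for the curvature energies of \cite{Li} which is not affected by the velocity jump. We write (\ref{euler}) as $\partial_tu=-i\Lambda(u+\B(u))$, where $u+\B(u)$ is the gradient of the physical energy and $\B$ has order zero. The Hessian of the physical energy then controls any product of $\partial_t$, $\Omega$ and the scaling field applied to $u$. The equation converts each $\partial_t$ into $\frac32$ space derivatives, which is exactly what the commutators cost. No paradifferential calculus or good unknown is needed, and the same estimate gives the local theory. The Hamiltonian structure is classical \cite{BB}, and time derivatives have been used for this purpose in capillary problems, for instance in \cite{RT,La}.

The second point is the quadratic term, which is $\rho_1-\rho_2$ times that of a single fluid. For it we use three ideas of \cite{GMS2}: the scaling and rotation fields, the associated linear decay estimate, and the vanishing of the interaction at the space-time resonances. We prove the versions that we need.

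Section 2 derives the equation for $u$ and the multilinear bounds. Section 3 contains the energy estimates and the local theory. Section 4 proves global existence and decay, and Section 5 proves scattering and Corollary \ref{cor}. Two linear estimates are in the Appendix.

\medskip
\noindent{\bf Notations.}
Implicit constants may depend on $\delta$, but never on the densities. We put $\langle t\rangle=\sqrt{1+t^2}$ and $\langle f,g\rangle=\operatorname{Re}\int f\cdot\bar g$. Differentials and multilinear maps are understood over $\R$. The Littlewood--Paley operators $P_k$, $k\in\mathbb Z$, have smooth real radial symbols supported in $2^{k-1}\le|\xi|\le2^{k+1}$. We set $S=\frac32t\partial_t+x\cdot\nabla$ and $\W=W^{3,16}(\R^2)$, so that $H^4\subset\W\subset W^{2,\infty}$. For $\tau\ge1$ let
\begin{align*}
\|f\|_*&=\|f\|_{L^2}+\||D|^{-\delta}f\|_{L^2},\\
\|f\|_Y&=\sum_k2^{\frac k2}\langle2^k\rangle^3\|P_kf\|_{L^\infty},\qquad \|f\|_{X_\tau}=\|f\|_{H^5}+\tau\|f\|_Y,\\
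\|f\|_{Y_\delta}&=\sup_k\big(2^{(\frac12-\delta)k}+2^{\frac92k}\big)\|P_kf\|_{L^\infty}.
\end{align*}
Clearly $\|f\|_Y\lesssim\|f\|_{Y_\delta}$. By Bernstein's inequality, $\|f\|_Y\lesssim\|f\|_{H^5}$ and $\|f\|_{Y_\delta}\lesssim\|f\|_{H^6}$. Interpolating each $P_kf$ between $L^2$ and $L^\infty$ gives
\begin{equation}\label{Wdecay}
\|f\|_{\W}\lesssim\sum_k\min\big(2^k,\tau^{-1}2^{-\frac k2}\big)^{\frac78}\|f\|_{X_\tau}\lesssim\tau^{-\frac7{12}}\|f\|_{X_\tau}.
\end{equation}

\section{Master equation}

Write $u=w+i\theta$, and let $u\in H^\infty$ be small in $H^5$. Then $p:=\nabla h=\mathbf Rw$, where $\mathbf R=\nabla|D|^{-1}$. We map both fluids to the lower half space by setting
\[
\Phi_j=(\Phi_j',\Phi_j^3)=\nabla_{x,z}\big[\phi_j(x,h(x)+\sigma_jz)\big],\qquad z<0 .
\]
At corresponding points $\nabla\phi_j=\Phi'_j-\sigma_jp\,\Phi_j^3$ and $\partial_z\phi_j=\sigma_j\Phi_j^3$. Hence
\[
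|\nabla_{x,z}\phi_j|^2=(I+A_j)\Phi_j\cdot\Phi_j,\qquad
A_j=\begin{pmatrix}0&-\sigma_jp\\-\sigma_jp^T&|p|^2\end{pmatrix}.
\]
We regard $\Phi_j$ as a function of $x$ with values in the Hilbert space $\mathfrak h=L^2((-\infty,0))^3$.

Let $E\theta=\nabla_{x,z}e^{z|D|}|D|^{-1/2}\theta$. This is an isometry from $L^2(\R^2)$ to $L^2(\R^2;\mathfrak h)$. Let $\mathbb P$ be the orthogonal projection onto the closure of the gradients of test functions supported in $z<0$. Then $\mathbb PE=0$.

Put $\theta_j=|D|^{1/2}\psi_j$. The potential $\phi_j$ has trace $\psi_j$ when $\Phi_j-E\theta_j\in\operatorname{ran}\mathbb P$, and it is harmonic when $\mathbb P(I+A_j)\Phi_j=0$. Therefore
\begin{equation}\label{Phi}
\Phi_j=(I+\mathbb PA_j)^{-1}E\theta_j .
\end{equation}
By Green's formula, the kinematic conditions in (\ref{euler}) say that $\sigma_j\partial_th=|D|^{1/2}E^*(I+A_j)\Phi_j=|D|^{1/2}K_j\theta_j$, where
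\begin{equation}\label{Kj}
K_j=I+E^*A_j(I+\mathbb PA_j)^{-1}E .
\end{equation}
The operator $K_j$ is symmetric, and $\langle K_j\theta_j,\theta_j\rangle=\langle(I+A_j)\Phi_j,\Phi_j\rangle$. Since $\theta=\sum\sigma_j\rho_j\theta_j$, the two kinematic conditions are equivalent to
\begin{equation}\label{kin}
\partial_th=|D|^{\frac12}\mathcal K\theta,\qquad \theta_j=\sigma_jK_j^{-1}\mathcal K\theta,\qquad \mathcal K=(\rho_1K_1^{-1}+\rho_2K_2^{-1})^{-1}.
\end{equation}

For the dynamic condition, define
\begin{equation}\label{J}
J_j=\int_{-\infty}^0\Phi_j^3\,(\Phi'_j-\sigma_jp\,\Phi_j^3)\,dz .
\end{equation}
Thus $J_1=\int_{-\infty}^h\partial_z\phi_1\nabla\phi_1\,dz$. As $\phi_1$ is harmonic, we find, with all terms on the right evaluated at $z=h$,
\begin{align*}
\dv J_1&=\partial_z\phi_1\,\nabla h\cdot\nabla\phi_1+\tfrac12|\nabla\phi_1|^2-\tfrac12(\partial_z\phi_1)^2\\
&=\tfrac12|\nabla_{x,z}\phi_1|^2-\partial_th\,\partial_z\phi_1 .
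\end{align*}
The reflection $z\mapsto-z$ gives the same identity for $j=2$. Since $\partial_t\psi_j=\partial_t\phi_j+\partial_th\,\partial_z\phi_j$, the last equation of (\ref{euler}) becomes
\begin{equation}\label{dyn}
\partial_t\psi=\dv\mathbf F,\qquad \mathbf F=\frac p{\sqrt{1+|p|^2}}-\sum_j\sigma_j\rho_jJ_j .
\end{equation}

The physical energy is
\[
\mathcal H(u)=\frac12\langle\mathcal K\theta,\theta\rangle+\int\big(\sqrt{1+|p|^2}-1\big)\,dx .
\]
Let a dot denote a variation of $p$. At fixed $\theta_j$ we have $\dot\Phi_j\in\operatorname{ran}\mathbb P$, which is orthogonal to $(I+A_j)\Phi_j$. Differentiating the formula for $\mathcal K$, we obtain
\[
\langle\dot{\mathcal K}\theta,\theta\rangle=\sum_j\rho_j\langle\dot K_j\theta_j,\theta_j\rangle=\sum_j\rho_j\langle\dot A_j\Phi_j,\Phi_j\rangle=-2\sum_j\sigma_j\rho_j\langle\dot p,J_j\rangle .
\]
So the $L^2$ gradient of $\mathcal H$ is
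\[
u+\B(u):=\mathbf R^*\mathbf F+i\mathcal K\theta ,\qquad \mathbf R^*=-|D|^{-1}\dv .
\]
Equations (\ref{kin}) and (\ref{dyn}) now take the form
\begin{equation}\label{master}
\partial_tu=-i\Lambda\big(u+\B(u)\big).
\end{equation}
Conversely, a solution of (\ref{master}) gives a solution of (\ref{euler}) through (\ref{kin}) and (\ref{Phi}). Like (\ref{euler}), equation (\ref{master}) is invariant under $u(t)\mapsto\bar u(-t)$ and under
\begin{equation}\label{sym}
u(t,x)\mapsto u\big(e^{\frac32y_1}t,\,e^{y_1}O_{y_2}x\big),\qquad y\in\R^2,
\end{equation}
where $O_{y_2}$ is the rotation by the angle $y_2$.

The next lemma says that $\B$ has order zero. Expansions of this kind are standard for the Dirichlet--Neumann operator, see \cite{NR}. What matters here is that any one argument may be measured in $H^s$, while all the others are measured in $\W$.

\begin{lemma}\label{multi}
For $u$ small in $H^5$ we have $\B(u)=\sum_{n\ge2}\B_n(u,\dots,u)$, where the $\B_n$ are symmetric $n$-linear maps commuting with translations, and
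\begin{equation}\label{Bn}
\|\B_n(V_1,\dots,V_n)\|_{H^s}\le C_*^n\|V_1\|_{H^s}\prod_{i=2}^n\|V_i\|_{\W},\qquad0\le s\le2,
\end{equation}
with an absolute constant $C_*$. The same bound holds for the terms in the expansion of $\theta_j$, and for $\partial_{\rho_2}\B_n$ (with $\rho_1=1-\rho_2$).
\end{lemma}

\begin{proof}
Expand each inverse in (\ref{Phi})--(\ref{kin}) in a Neumann series, using $\mathcal K^{-1}=I+\sum\rho_j(K_j^{-1}-I)$, and expand $p/\sqrt{1+|p|^2}$ in powers of $p$. Every resulting term is obtained from copies of $w$ and $\theta$ by two kinds of operations.

The first kind consists of $\mathbf R,\mathbf R^*,E,E^*,\mathbb P$ and constant matrices. By Lemma \ref{mikhlin}, these are bounded on the scalar or $\mathfrak h$-valued spaces $\W$ and $H^s$.

The second kind consists of bounded bilinear maps applied pointwise in $x$, namely multiplication by a scalar function and the $z$-integral in (\ref{J}). These map $\W\times\W$ to $\W$. They also map $\W\times H^s$ and $H^s\times\W$ to $H^s$. For $s=0,2$ this follows from $\W\subset W^{2,\infty}$, and for the other $s$ by interpolation.

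Consequently each term satisfies a bound of the form (\ref{Bn}), whichever of its arguments is placed in $H^s$. The constant is its coefficient times the product of the norms of the operations in it. To add these constants, replace in the expansions every operation by a bound for its norms, every coefficient by its modulus, and $w,\theta$ by a variable $r$. The result is built from finitely many sums, products, and substitutions of series without constant term into geometric or binomial series. It therefore has a positive radius of convergence, and (\ref{Bn}) follows after symmetrization. The linear term of $\mathbf R^*\mathbf F+i\mathcal K\theta$ is $u$, so $\B$ starts at degree two.

Finally, $\B_n$ is a polynomial in $\rho_2$, and the majorant can be chosen uniformly for complex $|\rho_2|\le2$. Cauchy's estimate gives the bound for $\partial_{\rho_2}\B_n$.
\end{proof}

We fix $c_0>0$ so small that $\|u\|_{H^5}\le c_0$ implies that these expansions are valid, that $C_*\|u\|_\W\le\frac12$, and that
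\begin{equation}\label{small}
\|\B(u)\|_{H^s}\le\tfrac1{10}\|u\|_{H^s},\qquad \|\B'(u)\|_{H^s\to H^s}\le\tfrac1{10},\qquad0\le s\le2 .
\end{equation}
The operator $\mathcal L(u)=I+\B'(u)$ is the Hessian of $\mathcal H$, so it is symmetric on $L^2$.

It remains to compute the quadratic term. Let $K^{(1)}$ be the part of $K_1$ which is linear in $w$. Then $\mathcal K=I+(\rho_1-\rho_2)K^{(1)}+\cdots$, so the cubic part of $\mathcal H$ is $\frac12(\rho_1-\rho_2)\Theta(w,\theta,\theta)$, where $\Theta(w,\theta,\tilde\theta)=\langle K^{(1)}\theta,\tilde\theta\rangle$. We write
\begin{equation}\label{split}
\B(u)=(\rho_1-\rho_2)Q(u,u)+\mathcal R(u),\qquad \mathcal R(u)=\sum_{n\ge3}\B_n(u,\dots,u).
\end{equation}
Here $Q$ is symmetric, $\operatorname{Im}Q(u,u)=K^{(1)}\theta$, and
\begin{equation}\label{Qdual}
\langle Q(V_1,V_2),V_3\rangle=\frac12\sum_{\rm cyclic}\Theta(\operatorname{Re}V_1,\operatorname{Im}V_2,\operatorname{Im}V_3).
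\end{equation}
By (\ref{Kj}) and an integration in $z$, the symbol of $\Theta$ on $\xi_1+\xi_2+\xi_3=0$ is
\begin{equation}\label{symbol}
\frac{\xi_1\cdot(|\xi_3|\xi_2+|\xi_2|\xi_3)}{|\xi_1||\xi_2|^{\frac12}|\xi_3|^{\frac12}(|\xi_2|+|\xi_3|)}
=-\frac{|\xi_2|^{\frac12}|\xi_3|^{\frac12}}{2|\xi_1|}\,\Big|\frac{\xi_2}{|\xi_2|}+\frac{\xi_3}{|\xi_3|}\Big|^2 .
\end{equation}

\begin{lemma}\label{null}
For $0\le s\le2$,
\begin{align}
\||D|^{\frac12}Q(V,W)\|_{H^s}&\lesssim\|V\|_Y\|W\|_{H^s},\label{Q1}\\
\|Q(V,W)\|_{L^2}&\lesssim\sum_k\|P_kV\|_{L^\infty}\|W\|_{L^2}.\label{Q2}
\end{align}
\end{lemma}

\begin{proof}
Localize (\ref{symbol}) smoothly to $|\xi_i|\sim2^{k_i}$, and let $k_-,k_+$ be the least and the greatest of the $k_i$.

If $k_1\ge k_+-10$, we expand the square. The localized symbol is then a finite sum of products of multipliers in the separate variables. The $L^1$ norms of their kernels have product $O(2^{(k_2+k_3)/2-k_1})=O(2^{(k_--k_+)/2})$.

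If $k_1<k_+-10$, then $|\xi_2|\sim|\xi_3|\sim2^{k_+}$. With $\omega(\xi)=\xi/|\xi|$ we have
\[
\omega(\xi_2)+\omega(\xi_3)=-\int_0^1(\xi_1\cdot\nabla\omega)(\xi_2+r\xi_1)\,dr .
\]
So the localized symbol is $2^{k_1-k_+}$ times a function of $(2^{-k_1}\xi_1,2^{-k_+}\xi_2)$ which is bounded in $C_c^\infty$. Its kernel has $L^1$ norm $O(2^{k_1-k_+})$.

In both cases H\"older's inequality applies with any one of the three functions in $L^\infty$. By (\ref{Qdual}) and duality,
\[
\|P_{k_3}Q(P_{k_1}V,P_{k_2}W)\|_{L^2}\lesssim2^{\frac{k_--k_+}2}\|P_{k_1}V\|_{L^\infty}\|P_{k_2}W\|_{L^2}.
\]
Fix $k_1$. If $k_2\ge k_1+10$, then $|k_3-k_2|\le2$ and the factor is $O(2^{(k_1-k_3)/2})$, and we sum by orthogonality. If $k_2<k_1+10$, then $k_3\le k_1+12$, the sum of the factors over $k_2,k_3$ is $O(1)$, and $2^{k_3/2}\langle2^{k_3}\rangle^s\lesssim2^{k_1/2}\langle2^{k_1}\rangle^2$. Summing over $k_1$ gives both estimates.
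\end{proof}

In particular, (\ref{Bn}) and (\ref{Q2}) show that for $\|u\|_{H^5}\le c_0$,
\begin{equation}\label{second}
\|\B''(u)[V,\cdot\,]\|_{L^2\to L^2}\lesssim\sum_k\|P_kV\|_{L^\infty}+\|u\|_\W\|V\|_\W .
\end{equation}

\section{Local well-posedness and energy estimates}

Let $\Pi$ be either the identity or a sharp cutoff $\mathbf 1_{|D|\le\lambda}$. We consider families of solutions of
\begin{equation}\label{trunc}
\partial_tu=-i\Pi\Lambda(u+\B(u)),\qquad u=\Pi u,\qquad\|u\|_{H^5}\le c_0,
\end{equation}
which are smooth $H^\infty$-valued functions of $t$ and of a parameter $y\in\R^2$. Put
\[
\Gamma=(\partial_t,\partial_{y_1},\partial_{y_2}),\qquad Z^\gamma=\partial_x^\beta\Gamma^\alpha,\qquad[\gamma]=|\beta|+\tfrac32|\alpha|\quad\text{for }\gamma=(\beta,\alpha).
\]
In Section 4 the family will be (\ref{sym}), so that $\partial_{y_1}$ and $\partial_{y_2}$ become $S$ and $\Omega$. For an integer $N\ge2$ and any $\tau\ge1$, define at each $(t,y)$
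\begin{gather*}
\E_N=\max_{|\alpha|\le N}\|\Gamma^\alpha u\|_{H^{\frac32(N-|\alpha|)}},\qquad m_N=\max_{[\gamma]\le\frac34N}\|Z^\gamma u\|_{X_\tau},\\
e_N=\sum_{|\alpha|\le N}\langle\mathcal L(u)\Gamma^\alpha u,\Gamma^\alpha u\rangle .
\end{gather*}
In this section $C_N(\cdot)$ denotes a nondecreasing function which depends on $N$, but not on $\Pi$ or $\tau$.

\subsection{Energy estimates}

Set $F_\gamma=Z^\gamma\B(u)-\B'(u)Z^\gamma u$. Then $W=Z^\gamma u$ solves
\begin{equation}\label{lin}
\partial_tW=-i\Pi\Lambda\big(\mathcal L(u)W+F_\gamma\big).
\end{equation}

\begin{lemma}\label{leibniz}
Let $[\gamma]\le\frac32N$, $0\le s\le2$ and $m=m_N$. Then
\begin{align}
\|Z^\gamma\B(u)\|_{H^s}&\le C_N(m)\,m\max_{\gamma'\le\gamma}\|Z^{\gamma'}u\|_{H^s},\label{La}\\
\|\Lambda Z^\gamma\B(u)\|_*&\le C_N(m)\,m\,\tau^{-1}\max_{\gamma'\le\gamma}\|Z^{\gamma'}u\|_{H^{3/2}},\label{Lb}\\
\|\Lambda Z^\gamma\mathcal R(u)\|_*&\le C_N(m)\,m^2\tau^{-\frac76}\max_{\gamma'\le\gamma}\|Z^{\gamma'}u\|_{H^{3/2}}.\label{Lc}
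\end{align}
The bounds (\ref{La}) and (\ref{Lb}) also hold with $F_\gamma$ in place of $Z^\gamma\B(u)$. In that case, if $\gamma\ne0$, the index $\gamma'=\gamma$ can be omitted from the maximum.
\end{lemma}

\begin{proof}
By the Leibniz rule, $Z^\gamma\B_n(u,\dots,u)$ is a sum of $n^{|\gamma|}$ terms $\B_n(Z^{\gamma_1}u,\dots,Z^{\gamma_n}u)$ with $\sum\gamma_i=\gamma$. We may assume that $[\gamma_1]$ is the largest, so that $[\gamma_i]\le\frac34N$ for $i\ge2$.

Let $n\ge3$ and apply (\ref{Bn}). By (\ref{Wdecay}), we can bound two of the $\W$ norms by $Cm\tau^{-7/12}$. Among the others, at most $|\gamma|$ carry derivatives, and we bound these by $Cm$. The rest are at most $1/(2C_*)$. Thus the $H^s$ norm of the term is at most $C_N(m)m^2\tau^{-7/6}2^{-n}\|Z^{\gamma_1}u\|_{H^s}$, and the sum over all terms and all $n\ge3$ converges. Since $\|\Lambda F\|_*\lesssim\|F\|_{H^{3/2}}$, this proves (\ref{Lc}), and it bounds the contribution of $\mathcal R$ to (\ref{La}) and (\ref{Lb}).

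For $n=2$ we use (\ref{Bn}) in (\ref{La}). In (\ref{Lb}) we use (\ref{Q1}) in the form
\begin{equation}\label{Qstar}
\|\Lambda Q(V,W)\|_*\lesssim\||D|^{\frac12}Q(V,W)\|_{H^1}\lesssim\|V\|_Y\|W\|_{H^1}.
\end{equation}
If $\gamma\neq0$, the terms with $\gamma_1=\gamma$ add up to $\B'(u)Z^\gamma u$, so they are absent from $F_\gamma$. Finally, $F_0=\sum(1-n)\B_n(u,\dots,u)$ is estimated like $\B(u)$.
\end{proof}

\begin{proposition}\label{energy}
For a family of solutions of (\ref{trunc}) and $N\ge2$,
\begin{align}
\E_N^2&\le C_N(m_N)\,e_N,\label{coercive}\\
|\partial_te_N|&\le C_N(m_N)\,m_N\,\tau^{-1}e_N.\label{growth}
\end{align}
\end{proposition}

\begin{proof}
By (\ref{small}), $e_N\sim\sum_{|\alpha|\le N}\|\Gamma^\alpha u\|_{L^2}^2$. Let $s\in\{0,\frac12\}$. For every $W$ we have $\|W\|_{H^{s+3/2}}\le C\|W\|_{L^2}+2\|\Lambda W\|_{H^s}$. For $W=Z^\gamma u$, equation (\ref{lin}) reads $\Lambda W=i\partial_tW-\Pi\Lambda(\B'(u)W+F_\gamma)$. We absorb $\B'(u)W$ by (\ref{small}) and use (\ref{La}) for $F_\gamma$. This gives
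\begin{multline}\label{elliptic}
\|Z^\gamma u\|_{H^{s+3/2}}\lesssim\|Z^\gamma u\|_{L^2}+\|\partial_tZ^\gamma u\|_{H^s}\\
+C_N(m_N)\max_{\gamma'\le\gamma,\ \gamma'\ne\gamma}\|Z^{\gamma'}u\|_{H^{s+3/2}} .
\end{multline}
For $\gamma=0$ we absorb $\B(u)$ itself, and the last term is absent.

We claim that $\|\Gamma^\alpha u\|_{H^r}^2\le C_N(m_N)e_N$ whenever $2r$ is a nonnegative integer and $r+\frac32|\alpha|\le\frac32N$. This is clear for $r=0$. If $r>0$, then $|\alpha|\le N-1$. The case $r=\frac32$ follows from (\ref{elliptic}) with $s=0$ and $\beta=0$, by induction on $|\alpha|$. It contains the cases $r=\frac12$ and $r=1$.

For $r\ge2$, write $r=k+s+\frac32$ with $k$ an integer, and apply (\ref{elliptic}) to all $\gamma=(\beta,\alpha)$ with $|\beta|\le k$. Each term on the right is a norm covered by the claim, either with a smaller $r$, or with the same $r$ and a smaller $|\alpha|$. Induction on $(r,|\alpha|)$ in lexicographic order proves the claim, and hence (\ref{coercive}).

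Now let $W=\Gamma^\alpha u$ with $|\alpha|\le N$, and $\gamma=(0,\alpha)$. Since $\mathcal L(u)$ is symmetric and $i\Pi\Lambda$ is skew-symmetric, (\ref{lin}) gives
\begin{equation}\label{identity}
\partial_t\langle\mathcal L(u)W,W\rangle=\langle\B''(u)[\partial_tu,W],W\rangle-2\langle\mathcal L(u)W,i\Pi\Lambda F_\gamma\rangle .
\end{equation}
The bound for $\Lambda F_\gamma$ in Lemma \ref{leibniz} involves only $\|\Gamma^{\alpha'}u\|_{H^{3/2}}$ with $|\alpha'|\le N-1$. So the last term is at most $C_N(m_N)m_N\tau^{-1}\E_N^2$ in absolute value.

For the first term we use (\ref{second}). Applying (\ref{trunc}) and Bernstein's inequality at the frequencies $k\le0$, we get
\begin{equation}\label{ut}
\sum_k\|P_k\partial_tu\|_{L^\infty}\lesssim\|\partial_tu\|_Y+\|u\|_Y+\|\Lambda\B(u)\|_{L^2}\le C_N(m_N)m_N\tau^{-1}.
\end{equation}
Also $\|u\|_\W\|\partial_tu\|_\W\lesssim m_N^2\tau^{-7/6}$ by (\ref{Wdecay}). Together with (\ref{coercive}), this proves (\ref{growth}).
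\end{proof}

We record two further facts. First, with $b_N=\max_{|\nu|\le N}\|\partial_y^\nu u\|_{H^{4N}}$,
\begin{equation}\label{initial}
\E_N\le C_N(b_N)\,b_N .
\end{equation}
Indeed, apply (\ref{trunc}), the Leibniz rule and (\ref{Bn}), measuring the differentiated factors in $H^4$. This gives $\|\partial_tZ^\gamma u\|_{L^2}\le C_\gamma(b)b$ with $b=\max_{\gamma'\le\gamma}\|Z^{\gamma'}u\|_{H^4}$. So each time derivative can be removed at the cost of four space derivatives, and (\ref{initial}) follows by induction on their number.

Second, suppose that $u$ and $\tilde u$ have $H^5$ norm at most $c_0$ and solve (\ref{master}) with additional source terms $G$ and $\tilde G$. Put $v=u-\tilde u$ and $\bar{\mathcal L}=\int_0^1\mathcal L(\tilde u+rv)\,dr$. Then $\partial_tv=-i\Lambda\bar{\mathcal L}v+G-\tilde G$. As in (\ref{identity}),
\begin{equation}\label{diff}
|\partial_t\langle\bar{\mathcal L}v,v\rangle|\lesssim\|\partial_t\bar{\mathcal L}\|_{L^2\to L^2}\|v\|_{L^2}^2+\|G-\tilde G\|_{L^2}\|v\|_{L^2}.
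\end{equation}
Here $\langle\bar{\mathcal L}v,v\rangle\sim\|v\|^2_{L^2}$, and $\partial_t\bar{\mathcal L}$ is controlled by (\ref{second}).

\subsection{Local Cauchy problem}

We need a local result which includes smooth dependence on parameters, since this will justify the use of $S$ and $\Omega$.

\begin{proposition}\label{local}
There is $c_1>0$ with the following property. Let $y\mapsto u_0^y\in H^\infty$ be smooth near $y=0$, and let $\|u_0^0\|_{H^{36}}\le c_1$. Then for small $y$, equation (\ref{master}) has a solution $u^y$ on $[0,1]$ with data $u_0^y$ and $\|u^y(t)\|_{H^5}\le c_0/2$. The map $(t,y)\mapsto u^y(t)\in H^\infty$ is smooth. The solution is unique in $C^1([0,T];H^\infty)$ for each $T\le1$.
\end{proposition}

\begin{proof}
Replacing $y$ by a small multiple of $y$, we may assume that the data satisfy $b_9\le2c_1$ for $|y|\le1$. Take $\Pi=\mathbf 1_{|D|\le\lambda}$. Then (\ref{trunc}) is a smooth ordinary differential equation in $\Pi L^2$. Let $u_\lambda$ be its solution with data $\Pi u_0^y$.

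We use Proposition \ref{energy} with $\tau=1$. For $N\ge9$ we have $\frac34N+5\le\frac32(N-1)$, and therefore $m_N\lesssim\E_{N-1}\le\E_N$. As long as $t\le1$ and $\E_9\le c_0/2$, estimates (\ref{coercive}), (\ref{growth}) and (\ref{initial}) give $\E_9\lesssim c_1$. If $c_1$ is small, a continuity argument shows that $u_\lambda$ exists on $[0,1]$ with $\E_9\le c_0/2$. For $N\ge10$, a bound for $\E_{N-1}$ makes (\ref{growth}) a linear differential inequality. By induction, every $\E_N$ is bounded uniformly in $t$, $y$ and $\lambda$.

The function $u_\lambda$ solves (\ref{master}) with the source $i(1-\Pi)\Lambda\B(u_\lambda)$, which is $O(\lambda^{-1/2})$ in $L^2$ by (\ref{small}). By (\ref{diff}) and Gronwall's inequality, $u_\lambda$ converges in $L^2$ as $\lambda\to\infty$, uniformly in $(t,y)$. Interpolating with the uniform bounds, we see that all derivatives in $(t,y)$ converge in $H^\infty$. The limit is the required family.

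If another solution agrees with $u^y$ at some time, its $H^5$ norm stays below $c_0$ for a short while afterwards, and (\ref{diff}) shows that the two agree there. This proves uniqueness.
\end{proof}

\section{Proof of global existence and decay}

The quadratic term has size $t^{-1}$ in $L^2$, which is not integrable. The following lemma gains a small power of $t$ from its oscillation. Because any positive power suffices, we can afford polynomial losses in the frequencies.

\begin{lemma}\label{bilinear}
There is $\kappa_0=\kappa_0(\delta)>0$ with the following property. Let $T\ge1$, let $\mathbb I\subset[T,2T]$ be an interval, and let $V_j=e^{-it\Lambda}g_j$ with $g_j\in C^1(\mathbb I;L^2)$, $j=1,2$. Suppose that on $\mathbb I$
\[
\|V_j\|_{H^1}+\|x\cdot\nabla g_j\|_{L^2}+\|\Omega g_j\|_{L^2}+T\|\partial_tg_j\|_{L^2}+T\|V_j\|_{Y_\delta}\le1 .
\]
Then
\[
\Big\|\int_{\mathbb I}e^{it\Lambda}\Lambda Q(V_1,V_2)\,dt\Big\|_*\lesssim T^{-\kappa_0}.
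\]
\end{lemma}

\begin{proof}
Let $\lambda=2^\ell$, with an integer $\ell\ge1$ to be chosen. In this proof $C$ denotes absolute constants.

{\it 1. Extreme frequencies.} We have $\|\sum_{|k|>\ell}P_kV_j\|_Y\lesssim\lambda^{-\delta}T^{-1}$. By (\ref{Qstar}) and the symmetry of $Q$, replacing both $V_j$ by $\sum_{|k|\le\ell}P_kV_j$ changes the integral by $O(\lambda^{-\delta})$. Moreover,
\[
\Big\|\Lambda\sum_{k<-\ell}P_kF\Big\|_*\lesssim\lambda^{\delta-1}\||D|^{\frac12}F\|_{L^2}.
\]
By (\ref{Q1}) and $\delta\le\frac12$, the output frequencies $k<-\ell$ also contribute $O(\lambda^{-\delta})$.

Write $g^+=g$ and $g^-=\bar g$. The Fourier transform of what remains is a sum, over $\iota_1,\iota_2\in\{+,-\}$, of integrals
\begin{equation}\label{osc}
\int_{\mathbb I}\int_{\R^2}e^{it\Psi}\,b(\xi,\eta)\,\widehat{g_1^{\iota_1}}(t,\xi-\eta)\,\widehat{g_2^{\iota_2}}(t,\eta)\,d\eta\,dt,
\end{equation}
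where
\[
\Psi=|\xi|^{\frac32}-\iota_1|\xi-\eta|^{\frac32}-\iota_2|\eta|^{\frac32}.
\]
The symbol $b$ is smooth and is supported where $|\xi|$, $|\eta|$ and $|\xi-\eta|$ lie in $[\frac1{2\lambda},4\lambda]$. By (\ref{symbol}), its derivatives of order at most $7$ are $O(\lambda^C)$.

{\it 2. Absence of space-time resonances.} We claim that on the support of $b$,
\begin{equation}\label{nonres}
|\Psi|+|\nabla_\eta\Psi|\gtrsim\lambda^{-\frac32}.
\end{equation}
The Hessian of $|\zeta|^{3/2}$ is at least $\frac34|\zeta|^{-1/2}$, and its gradient is odd. Hence
\[
|\nabla_\eta\Psi|\gtrsim\lambda^{-\frac12}|\iota_1(\xi-\eta)-\iota_2\eta| .
\]
This gives (\ref{nonres}) if $\iota_1\ne\iota_2$, and also if $\iota_1=\iota_2$ and $|\xi-2\eta|\ge|\xi|/10$. In the remaining case $|\eta|,|\xi-\eta|\le\frac{11}{20}|\xi|$, so that
\[
\Psi\ge\big(1-2(\tfrac{11}{20})^{\frac32}\big)|\xi|^{\frac32}\ge\tfrac16|\xi|^{\frac32}.
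\]
This proves (\ref{nonres}).

{\it 3. Integration by parts.} We write
\[
b\,e^{it\Psi}=b_0\,\partial_te^{it\Psi}+t^{-1}b_1\cdot\nabla_\eta e^{it\Psi},\qquad(b_0,b_1)=\frac{b\,(\Psi,\nabla_\eta\Psi)}{i(\Psi^2+|\nabla_\eta\Psi|^2)} .
\]
By (\ref{nonres}), the symbols $b_0$, $b_1$ and $\dv_\eta b_1$ are $O(\lambda^C)$ together with six derivatives. So their kernels are $O(\lambda^C)$ in $L^1(\R^4)$. The corresponding bilinear operators map $L^2\times L^\infty$ and $L^\infty\times L^2$ to $L^2$ with norm $O(\lambda^C)$.

In these operators $V_j$ may be replaced by $\sum_{|k|\le\ell+3}P_kV_j$, whose $L^\infty$ norm is $O(\lambda^{1/2}T^{-1})$. Furthermore,
\[
\|\nabla\widehat{g_j^\pm}\|_{L^2(|\xi|\ge1/(2\lambda))}\lesssim\lambda\big(\|g_j\|_{L^2}+\|x\cdot\nabla g_j\|_{L^2}+\|\Omega g_j\|_{L^2}\big)\lesssim\lambda .
\]
In (\ref{osc}), integrate the $b_0$ term by parts in $t$ and the $b_1$ term by parts in $\eta$. In each resulting term we place the differentiated profile, if there is one, in $L^2$, and one undifferentiated $V_j$ or $\bar V_j$ in $L^\infty$. The boundary terms in time are then $O(\lambda^CT^{-1})$ in $L^2$, and all the integrands are $O(\lambda^CT^{-2})$. Passing from $L^2$ to $\|\cdot\|_*$ costs $O(\lambda^\delta)$.

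Altogether we obtain the bound $O(\lambda^{-\delta}+\lambda^CT^{-1})$. The choice $\lambda\sim T^{1/(C+1)}$ proves the lemma with $\kappa_0=\delta/(C+1)$.
\end{proof}

We now prove Theorem \ref{main} by a continuity argument. By time reversal it suffices to consider $t\ge0$. From now on
\[
Z^\gamma=\partial_x^\beta\partial_t^{\alpha_0}S^{\alpha_1}\Omega^{\alpha_2},\qquad N=40,\qquad\tau=\langle t\rangle ,
\]
and we set
\[
m(t)=\max_{[\gamma]\le30}\|Z^\gamma u(t)\|_{X_{\langle t\rangle}},\quad \M_r(t)=\max_{[\gamma]\le r}\|Z^\gamma u(t)\|_*,\quad f_\gamma=e^{it\Lambda}Z^\gamma u .
\]
Let $T_*$ be the supremum of all $T$ such that the solution exists on $[0,T]$ and satisfies there
\begin{equation}\label{boot}
m(t)+\|u(t)\|_{H^{36}}\le\epsilon_1:=C_0\epsilon .
\end{equation}
The constant $C_0\ge1$ will be fixed in Step 5. We take $\epsilon_0$ so small that $\epsilon_1\le\min(1,c_1)$. The constants in Steps 1--4 are then independent of $C_0$.

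\medskip
{\bf Step 1.} We check that Section 3 applies. By hypothesis, $u_0^y(x)=u_0(e^{y_1}O_{y_2}x)$ is a smooth $H^\infty$-valued function of $y$. Suppose that $\|u(t)\|_{H^{36}}\le c_1$ on $[0,T]$. Finitely many applications of Proposition \ref{local} give a smooth family $u^y$ on $[0,T+1]$ for small $y$. By uniqueness, $u^y$ is given by (\ref{sym}) for $t\le T+\frac12$ and small $y$.

Hence at $y=0$ the operators $Z^\gamma$ of Section 3 are those just defined, $m_{40}=m$, and every $Z^\gamma u$ belongs to $C^\infty([0,T+\frac12];H^\infty)$. In particular $m$ is continuous. By (\ref{initial}) and (\ref{data}),
\[
m(0)+\|u_0\|_{H^{36}}\lesssim\E_{40}(0)\lesssim\epsilon .
\]
So $T_*>0$ if $C_0$ is large.

For $t<T_*$ we have
\begin{equation}\label{profile}
\partial_tf_\gamma=-ie^{it\Lambda}\Lambda Z^\gamma\B(u),
\end{equation}
and (\ref{Lb}) gives
\begin{equation}\label{dtf}
\|\partial_tf_\gamma\|_*\lesssim\epsilon_1\langle t\rangle^{-1}\max_{\gamma'\le\gamma}\|Z^{\gamma'}u\|_{H^2},\qquad[\gamma]\le58 .
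\end{equation}
Moreover $\M_{58}(0)\lesssim\epsilon$. When $\alpha_0=0$, the bound for $\|Z^\gamma u(0)\|_*$ follows from (\ref{data}). Otherwise $Z^\gamma u=\partial_tZ^{\gamma'}u=-i\Lambda Z^{\gamma'}(u+\B(u))$, and it follows from (\ref{Lb}) and $\E_{40}(0)\lesssim\epsilon$.

\medskip
{\bf Step 2.} We bound the high norms. Proposition \ref{energy} and (\ref{boot}) give $\partial_te_{40}\lesssim\epsilon_1\langle t\rangle^{-1}e_{40}$. Thus $\E_{40}(t)\lesssim\epsilon\langle t\rangle^{C_1\epsilon_1}$ for some $C_1\ge1$. The maximum in (\ref{dtf}) is at most a constant times $\E_{40}$. Integrating (\ref{dtf}) in time, we obtain
\begin{equation}\label{high}
\M_{58}(t)\lesssim\epsilon\langle t\rangle^{C_1\epsilon_1}.
\end{equation}

\medskip
{\bf Step 3.} We deduce decay from the norms $\M_r$. Since $S$ commutes with $e^{it\Lambda}$,
\[
x\cdot\nabla f_\gamma=e^{it\Lambda}SZ^\gamma u-\tfrac32t\,\partial_tf_\gamma .
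\]
Both $SZ^\gamma$ and $\Omega Z^\gamma$ are constant coefficient combinations of operators $Z^{\gamma'}$ with $[\gamma']\le[\gamma]+\frac32$. Also $\langle t\rangle\|\partial_tf_\gamma\|_*\lesssim\M_{[\gamma]+2}$ by (\ref{dtf}). For $[\gamma]\le41$ it follows that
\[
\|\partial_x^\beta(x\cdot\nabla)^j\Omega^lf_\gamma\|_*\lesssim\M_{[\gamma]+11},\qquad|\beta|\le4,\quad j\le1,\quad l\le3 .
\]
We apply Lemma \ref{decay} for $t\ge1$, and Bernstein's inequality for $t\le1$. For $[\gamma]\le41$ this yields
\begin{multline}\label{KS}
\|Z^\gamma u\|_{H^5}+\|x\cdot\nabla f_\gamma\|_{L^2}+\|\Omega f_\gamma\|_{L^2}\\
+\langle t\rangle\|\partial_tf_\gamma\|_{L^2}+\langle t\rangle\|Z^\gamma u\|_{Y_\delta}\lesssim\M_{[\gamma]+11}(t).
\end{multline}
In particular,
\begin{equation}\label{mM}
m(t)+\|u(t)\|_{H^{41}}\lesssim\M_{41}(t).
\end{equation}

\medskip
{\bf Step 4.} We show that $\M_{41}$ does not grow. Let $[\gamma]\le41$ and $1\le t\le t'\le2t$, with $t'<T_*$. Insert (\ref{split}) into (\ref{profile}).

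The term $Z^\gamma Q(u,u)$ is a finite sum of terms $Q(Z^{\gamma_1}u,Z^{\gamma_2}u)$ with $\gamma_1+\gamma_2=\gamma$. By (\ref{KS}) and (\ref{high}), each factor satisfies the hypothesis of Lemma \ref{bilinear} on $[t,t']$ after division by $C\epsilon t^{C_1\epsilon_1}$. The term $Z^\gamma\mathcal R(u)$ is bounded by (\ref{Lc}) and (\ref{high}). Therefore
\[
\|f_\gamma(t')-f_\gamma(t)\|_*\lesssim\epsilon^2t^{2C_1\epsilon_1-\kappa_0}+\epsilon_1^2\epsilon\,t^{C_1\epsilon_1-\frac16}.
\]
Put $\kappa=\frac12\min(\kappa_0,\frac16)$ and assume that $2C_1\epsilon_1\le\kappa$. Summing over dyadic intervals, we get
\begin{equation}\label{cauchy}
\|f_\gamma(t')-f_\gamma(t)\|_*\lesssim\epsilon_1\epsilon\,t^{-\kappa},\qquad1\le t\le t'<T_*,\quad[\gamma]\le41 .
\end{equation}
Together with (\ref{high}) for $t\le1$, this shows that $\M_{41}\lesssim\epsilon$ on $[0,T_*)$.

\medskip
{\bf Step 5.} By (\ref{mM}) and Step 4, the left side of (\ref{boot}) is at most $C_2\epsilon$ on $[0,T_*)$, with $C_2$ independent of $C_0$. Choose $C_0\ge2C_2$ large enough for Step 1. Then choose $\epsilon_0$ so that the smallness conditions imposed on $\epsilon_1$ hold. If $T_*$ were finite, Step 1 and continuity would extend both the solution and (\ref{boot}) beyond $T_*$. Hence $T_*=\infty$. Smoothness and uniqueness follow from Proposition \ref{local}.

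It remains to prove (\ref{res1}) and (\ref{res2}). We have shown that
\[
\|u\|_{H^{41}}+\|u\|_*+\langle t\rangle\|u\|_{Y_\delta}\lesssim\epsilon .
\]
By Bernstein's inequality, for $a=0$ and $a=\delta$,
\[
\|P_ku\|_{L^\infty}\lesssim\epsilon\,2^{ak}\min\big(2^k,\langle t\rangle^{-1}2^{-\frac k2}\big).
\]
Summing in $k$ with $a=0$ gives the bound for $\nabla h$. Multiplying by $2^{-k}$ and summing with $a=\delta$ gives the bound for $h$. Also $\|\nabla^2h\|_{L^\infty}\lesssim\|u\|_Y\lesssim\epsilon\langle t\rangle^{-1}$.

By (\ref{kin}), the quadratic parts of $\mathcal K\theta$ and $\theta_j$ are bounded multiples of $K^{(1)}\theta=\operatorname{Im}Q(u,u)$. So (\ref{Q1}), Lemma \ref{multi} and (\ref{Wdecay}) give
\[
\||D|^{\frac12}(\mathcal K\theta-\theta)\|_{H^{3/2}}+\||D|^{\frac12}(\theta_j-\sigma_j\theta)\|_{H^{3/2}}\lesssim\epsilon^2\langle t\rangle^{-1}.
\]
The linear parts of $\partial_th=|D|^{1/2}\mathcal K\theta$ and $\nabla\psi_j=\mathbf R|D|^{1/2}\theta_j$ are bounded in $L^\infty$ by $C\|u\|_Y$. Thus $\partial_th$ and $\nabla\psi_j$ are $O(\epsilon\langle t\rangle^{-1})$ in $L^\infty$. On the interface,
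\[
\partial_z\phi_j=\frac{\partial_th+\nabla h\cdot\nabla\psi_j}{1+|\nabla h|^2},\qquad\nabla\phi_j=\nabla\psi_j-\partial_z\phi_j\nabla h ,
\]
so the same bound holds for $\nabla_{x,z}\phi_j$ there. All $x$-derivatives of $\Phi_j$ are square integrable, and by Laplace's equation so are all its derivatives. Hence the harmonic field $\nabla_{x,z}\phi_j$ vanishes at infinity, and the maximum principle completes the proof of (\ref{res2}).

\section{Proof of scattering}

Take $Z^\gamma=\partial_x^\beta$ with $|\beta|\le41$ in (\ref{cauchy}). Then $e^{it\Lambda}u(t)$ converges in $H^{41}$ to some $u_+$ as $t\to+\infty$, at the rate stated in (\ref{res3}). Time reversal gives $u_-$. This finishes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\mu=|\rho_2-\tilde\rho_2|\in(0,1]$ and $t\ge0$. Denote by $\B$ and $\tilde\B$ the two nonlinearities. Then $\tilde u$ solves the equation of $u$ with the source $\tilde G=-i\Lambda(\tilde\B-\B)(\tilde u)$. By (\ref{split}), (\ref{Qstar}), (\ref{Wdecay}) and the bound for $\partial_{\rho_2}\B_n$ in Lemma \ref{multi},
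\[
\|\tilde G\|_{L^2}\lesssim\mu\epsilon^2\langle t\rangle^{-1}.
\]
Applying (\ref{ut}) and (\ref{Wdecay}) to both solutions, we obtain from (\ref{second}) that $\|\partial_t\bar{\mathcal L}\|_{L^2\to L^2}\lesssim\epsilon\langle t\rangle^{-1}$. So (\ref{diff}) and Gronwall's inequality give
\[
\|u(t)-\tilde u(t)\|_{L^2}\lesssim\mu\epsilon\langle t\rangle^{C\epsilon}.
\]
This proves the claim for $t\le T:=\mu^{-1/\kappa}$. For $t\ge T$, (\ref{cauchy}) gives
\[
\|u(t)-\tilde u(t)\|_{L^2}\le\|u(T)-\tilde u(T)\|_{L^2}+C\epsilon^2T^{-\kappa}\lesssim\epsilon\mu^{1-C\epsilon/\kappa}.
\]
Negative times follow by time reversal.
\end{proof}

\section{Appendix}

We use Mikhlin's theorem for Hilbert spaces $\mathfrak h_1,\mathfrak h_2$ \cite[Theorem 6.1.6]{BL}. It states that if a symbol $a$ on $\R^2\setminus\{0\}$ satisfies
\[
\|\partial_\xi^\beta a(\xi)\|_{\mathfrak h_1\to\mathfrak h_2}\lesssim|\xi|^{-|\beta|},\qquad|\beta|\le2,
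\]
then $a(D)$ is bounded from $L^q(\R^2;\mathfrak h_1)$ to $L^q(\R^2;\mathfrak h_2)$ for $1<q<\infty$.

\begin{lemma}\label{mikhlin}
The operators $\mathbf R,\mathbf R^*,E,E^*,\mathbb P$ are bounded between the corresponding scalar or $\mathfrak h$-valued spaces $\W$, and likewise for $H^s$.
\end{lemma}

\begin{proof}
All of them are Fourier multipliers in $x$, so it suffices to check the condition above. This is clear for $\mathbf R$. The symbol of $E$ is $|\xi|^{-1/2}(i\xi,|\xi|)e^{z|\xi|}$. Its derivative of order $\beta$ is bounded by $C|\xi|^{1/2-|\beta|}(1+|z||\xi|)^{|\beta|}e^{z|\xi|}$, whose $L^2_z$ norm is $O(|\xi|^{-|\beta|})$. The adjoints satisfy the same bounds.

To compute $\mathbb P\Phi$, one extends $\Phi'$ oddly and $\Phi^3$ evenly in $z$, applies $\nabla_{x,z}\Delta_{x,z}^{-1}\dv_{x,z}$, and restricts to $z<0$. After a Fourier transform in $z$, the symbol of the middle operator is multiplication on $L^2_\zeta$ by $(\xi,\zeta)\otimes(\xi,\zeta)/(|\xi|^2+\zeta^2)$. Its $\xi$-derivatives of order $\beta$ are $O(|\xi|^{-|\beta|})$, uniformly in $\zeta$.
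\end{proof}

The last lemma is a dyadic form of the linear decay estimate of \cite{GMS2}.

\begin{lemma}\label{decay}
Let $\tilde P_k=\mathbf 1_{2^{k-1}\le|D|\le2^{k+1}}$. For $t>0$ and $k\in\mathbb Z$,
\[
\|P_ke^{-it\Lambda}f\|_{L^\infty}\lesssim t^{-1}2^{-\frac k2}\sum_{j\le1,\ l\le3}\|\tilde P_k(x\cdot\nabla)^j\Omega^lf\|_{L^2}.
\]
\end{lemma}

\begin{proof}
By scaling we may take $k=0$. In polar coordinates write $\varrho\,\widehat{P_0f}=\sum_ng_n(\varrho)e^{in\vartheta}$. The $g_n$ are supported in $[\frac12,2]$, and $(\sum\langle n\rangle^6\|g_n\|_{H^1}^2)^{1/2}$ is bounded by a constant times the sum on the right side. By the Cauchy--Schwarz inequality in $n$, it suffices to show that for $r\ge0$,
\[
\Big|\iint e^{-it\varrho^{3/2}+ir\varrho\cos\vartheta+in\vartheta}g_n(\varrho)\,d\vartheta\,d\varrho\Big|\lesssim t^{-1}\langle n\rangle^2\|g_n\|_{H^1}.
\]
If $r\le t/2$, the $\varrho$-derivative of the phase has modulus at least $t/2$, and its second derivative is $O(t)$. One integration by parts gives the bound.

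Let $r>t/2$. Choose a smooth $\chi$ on the circle, supported in $|\vartheta|<2\pi/3$, with $\chi(\vartheta)+\chi(\vartheta-\pi)=1$. With $s=r\varrho$, the $\vartheta$-integral of $e^{is\cos\vartheta+in\vartheta}$ equals $e^{is}a_+(s)+(-1)^ne^{-is}a_-(s)$, where
\[
a_\pm(s)=\int e^{\pm is(\cos\vartheta-1)}\chi(\vartheta)e^{in\vartheta}\,d\vartheta .
\]
Van der Corput's lemma bounds such an integral by $Cs^{-1/2}$ times the $C^1$ norm of its amplitude. In $a'_\pm$ we first write $\cos\vartheta-1=-\tan(\vartheta/2)\sin\vartheta$ and integrate by parts once. This gives
\[
|a_\pm(s)|+s|a_\pm'(s)|\lesssim\langle n\rangle^2s^{-\frac12}.
\]
Hence $a_\pm(r\varrho)g_n(\varrho)$ has total variation $O(t^{-1/2}\langle n\rangle^2\|g_n\|_{H^1})$. The phases $-t\varrho^{3/2}\pm r\varrho$ have second derivative of size $t$. So van der Corput's lemma in $\varrho$ gives the remaining factor $t^{-1/2}$.
\end{proof}

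\end{document}
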